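\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\gauss}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Cl}{Cl}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{conjecture}[lemma]{Conjecture}
\newtheorem{heuristic}[lemma]{Heuristic}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

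\begin{document}
\title{Independence of the $4$-ranks of consecutive quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $4$-ranks of the narrow class groups of $\QQ(\sqrt{\ell_1(n)}),\dots,\QQ(\sqrt{\ell_s(n)})$ are asymptotically independent whenever $\ell_1,\dots,\ell_s$ are pairwise non-proportional linear polynomials. This is the analogue for $4$-ranks of Chowla's conjecture. The result is unconditional, and it holds in natural density for any number of fields.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{CL} Cohen and Lenstra proposed a probabilistic model for the odd part of the class group of a quadratic field, and Gerth \cite{G84,G87} adapted it to the prime $2$. Genus theory determines the $2$-rank, so the first invariant that the model treats as random is the $4$-rank. For a non-square integer $a$, let $\Cl^+$ be the narrow class group of $\QQ(\sqrt a)$ and put
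\[
r_4(a)=\dim_{\FF_2}2\Cl^+/4\Cl^+ .
\]
For a square $a$ put $r_4(a)=0$. With $\eta_r=\prod_{j=1}^r(1-2^{-j})$, define
\[
\pi_-(r)=\frac{2^{-r^2}\eta_\infty}{\eta_r^2},\qquad
\pi_+(r)=\frac{2^{-r(r+1)}\eta_\infty}{\eta_r\eta_{r+1}} .
\]

\begin{conjecture}[Gerth]\label{conj:gerth}
For every $r\ge0$, the positive integers $n$ with $r_4(\pm n)=r$ have density $\pi_\pm(r)$.
\end{conjecture}

Fouvry and Kl\"uners \cite{FK} proved this conjecture, building on Heath-Brown's work on Selmer groups \cite{HB}. Smith \cite{Smith} later determined the distribution of the whole $2$-primary part.

One also expects the model to describe several fields at once, provided that they have no algebraic reason to interact.

\begin{heuristic}\label{heur}
As $n$ varies, the class groups of $\QQ(\sqrt{n+1}),\dots,\QQ(\sqrt{n+s})$ behave like independent samples from the Cohen--Lenstra--Gerth model.
\end{heuristic}

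With the Liouville function in place of the class group, this is Chowla's conjecture. Class groups of consecutive fields have mainly been studied through Iizuka's conjecture \cite{Iizuka} on the simultaneous divisibility of their class numbers, where the known constructions give thin sets of $n$. Xu and Zhu \cite{XZ} recently proved the independence of $4$-ranks for certain correlated pairs of imaginary quadratic fields. Koymans, Pagano and Sofos \cite{KPS} adapted Heath-Brown's method to weighted and polynomial families, where they obtain the order of magnitude of moments.

The character sum method is multiplicative. It varies the prime factors of the discriminant one at a time, and this destroys the factorization of the neighbouring integers. We overcome this difficulty and establish Heuristic \ref{heur} for $4$-ranks.

\begin{theorem}\label{main}
Let $\ell_1,\dots,\ell_s\in\ZZ[n]$ be pairwise non-proportional polynomials of degree one, and let $\epsilon_i$ be the sign of the leading coefficient of $\ell_i$. Then for all $r_1,\dots,r_s\ge0$,
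\[
\lim_{X\to\infty}\frac1X\,\#\{1\le n\le X:\ r_4(\ell_i(n))=r_i\text{ for all }i\}=\prod_{i=1}^s\pi_{\epsilon_i}(r_i).
\]
\end{theorem}

As far as we know, this is new already for the pair $n,n+1$. As an example, the $n$ for which none of the class groups of $\QQ(\sqrt{-n-1}),\dots,\QQ(\sqrt{-n-s})$ has an element of order $4$ have density $\eta_\infty^s=(0.2887\ldots)^s$.

\begin{remark}
The hypothesis is preserved when $n$ is restricted to an arithmetic progression. The set of $n$ for which all $\ell_i(n)$ are square-free can be approximated in density by finite unions of progressions. Hence the same joint law holds within this set whenever it has positive density.
\end{remark}

\begin{remark}
We do not give a rate of convergence, and we prove nothing about $8$-ranks or odd parts. On the other hand, the $4$-rank is also shown to be independent of many other invariants of the neighbouring integers. See Proposition \ref{prop}.
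\end{remark}

Let us describe the argument. The prime factors of moderate size of nearby integers are independent, but we know almost nothing about the joint behaviour of their largest prime factors. We therefore allow the Legendre symbols involving large primes to be arbitrary, and arrange that there are too few of them to cause a correlation. To do so we divide $n$ by a small prime factor and multiply it by a product of many small primes, after which each integer is shared by many terms of the sum.

Several devices are borrowed. The removal of a prime factor goes back to K\'atai \cite{Katai}. Dilating a correlation, and playing a large deviation bound against the number of possible patterns, are ideas from the work of Matom\"aki, Radziwi\l\l{} and Tao \cite{MRT} and of Tao \cite{Tao} on Chowla's conjecture. Dilations with many prime factors were used by Pilatte \cite{Pilatte}. The division of integers into boxes follows Smith \cite{Smith}.

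In Section \ref{sec:redei} we recall R\'edei's description of the $4$-rank and state the correlation estimate behind Theorem \ref{main}. In Section \ref{sec:param} we parametrize the terms of the correlation by the edges of a hypergraph. Section \ref{sec:ranks} shows that many related R\'edei matrices have almost independent ranks, and Section \ref{sec:analytic} transfers this to almost all integers. The proof is completed in Section \ref{sec:proof}.

\section{R\'edei matrices and profiles}\label{sec:redei}

Write a fundamental discriminant as a product $D=\prod_{q\mid D}q^*$ of prime discriminants. The \emph{R\'edei matrix} $M$ of $D$ is the matrix over $\FF_2$, indexed by the primes dividing $D$, whose rows each sum to zero and which satisfies
\[
(-1)^{M_{qq'}}=\leg{q'^*}{q}\qquad(q\ne q').
\]
Row $q$ lists the values of the genus characters at the ideal above $q$.

\begin{lemma}[R\'edei \cite{Redei}]\label{redei}
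We have $r_4(D)=\dim\ker M-1$. If $D<0$, then the rows belonging to the primes that divide the square-free part $D'$ of $D$ add up to zero.
\end{lemma}

The second statement holds because the ideal $(\sqrt{D'})$ is principal.

\begin{definition}
The \emph{profile} of a positive square-free integer with prime factors $q_1<\dots<q_h$ consists of the residues $q_i\bmod 8$ and the symbols $(q_i/q_j)$ for $i<j$. A \emph{profile function} is a function $G:\ZZ\to[-1,1]$ such that $G(a)=0$ for $a\le0$, and such that for $a>0$ the value $G(a)$ depends only on the profile of the square-free part of $a$.
\end{definition}

By Lemma \ref{redei} and quadratic reciprocity, the indicator of $r_4(\pm a)=r$ on positive integers $a$ is a profile function. So is the Liouville function. By Monsky's appendix to \cite{HB}, so is any function with values in $[-1,1]$ of the $2$-Selmer rank of $y^2=x^3-a^2x$.

From now on we fix a sign $\epsilon$ and an integer $r\ge0$, and put
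\[
f(n)=\one_{r_4(\epsilon n)=r}-\pi_\epsilon(r).
\]

\begin{proposition}\label{prop}
Let $s\ge0$. Let $\ell_i(n)=a_in+b_i\in\ZZ[n]$ with $a_i>0$ for $1\le i\le s$, and suppose that $n,\ell_1(n),\dots,\ell_s(n)$ are pairwise non-proportional. Let $G_1,\dots,G_s$ be profile functions and let $w:\ZZ\to[-1,1]$ be periodic. Then
\[
F(n)=f(n)\,w(n)\prod_{i=1}^sG_i(\ell_i(n))
\]
satisfies $\sum_{n\le X}F(n)=o(X)$.
\end{proposition}

\section{Parameterizing the correlation}\label{sec:param}

Throughout, $X$ is large, $L=\log\log X$, and $p,q$ denote primes. We write $\omega(n)$ for the number of primes dividing $n$, and $\omega_\cQ(n)$ for the number of those in a set $\cQ$. For integers $A\ge4$ and $\tau\ge1$ and for $L^3\le P\le L^A$, put
\[
\cP=\{p:P<p\le2P\},\qquad
\cQ=\cQ_\tau=\{q:L^{(A+1)e^{\tau-1}}<q\le L^{(A+1)e^{\tau}}\},\qquad J=20(A+5).
\]
Note that $|\cP|\ge L^2$. Let $\cE=\cE_\tau$ be the set of $n$ with
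\[
\omega_\cQ(n)=3,\qquad\omega_\cQ(\ell_i(n))=J\quad(1\le i\le s).
\]
The imbalance between $3$ and $J$ is what will distinguish $n$ from its neighbours.

\begin{lemma}\label{reduction}
To prove Proposition \ref{prop}, it suffices to show for fixed $A$ and $\tau$, uniformly in $P$, that
\begin{equation}\label{goal}
\Sigma:=\sum_{p\in\cP}\sum_{u\le X/p}F(pu)\one_\cE(pu)=o\!\left(\frac{|\cP|X}{P}\right).
\end{equation}
\end{lemma}

\begin{proof}
Consider the intervals $(P,2P]$ with $P=2^jL^3\le L^A$ and $j\ge0$. The sum of $1/p$ over their primes is $\lambda=\log(A/3)+o(1)$. By the Tur\'an--Kubilius inequality,
\[
\sum_{n\le X}F(n)=\frac1\lambda\sum_p\sum_{u\le X/p}F(pu)+O(X\lambda^{-1/2}).
\]
Fix $T$. For $q\in\cQ_1\cup\dots\cup\cQ_T$, the conditions $q\mid pu$ and $q\mid\ell_i(pu)$ define $s+1$ distinct classes of $u$ modulo $q$. The product of these primes is $X^{o(1)}$, and $\sum_{q\in\cQ_\tau}1/q\to1$. Choose $u\le X/p$ at random. By the Chinese remainder theorem, the numbers $\omega_{\cQ_\tau}(pu)$ and $\omega_{\cQ_\tau}(\ell_i(pu))$ converge to independent Poisson variables of mean $1$, uniformly in $p$.

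The events $pu\in\cE_\tau$ are thus asymptotically independent, each of probability $\theta=e^{-s-1}/(3!\,J!^s)$. By Cauchy--Schwarz, inserting the weight $(T\theta)^{-1}\sum_{\tau\le T}\one_{\cE_\tau}(pu)$ changes the right-hand side by $O(X(T\theta)^{-1/2})+o(X)$. Now apply \eqref{goal}, and let $X$, $T$ and $A$ tend to infinity in this order.
\end{proof}

We now fix $A$ and $\tau$. Implied constants may depend on them and on the data in Proposition \ref{prop}. Put
\[
C=(A+1)e^\tau,\qquad R=\lfloor L^{1/20}\rfloor .
\]
All primes in $\cP\cup\cQ$ are at most $L^C$.

By the Landau--Page theorem \cite[Chapters 14 and 20]{Dav}, all but at most one of the non-trivial real primitive characters $\psi$ of conductor at most $\exp(L^{C+2})$ satisfy
\begin{equation}\label{page}
\sum_{q\le x}\psi(q)\log q\ll x\exp(-c\sqrt{\log x})\qquad\text{for }x\ge\exp(L^{2C+6}),
\end{equation}
with an absolute $c>0$. The possible exception has a real zero within $O(L^{-C-2})$ of $1$. If it exists, let $q_*$ be the largest prime factor of its conductor. Since $L(1,\psi)\ne0$ for each $\psi$, we have $q_*\to\infty$ with $X$. We delete $q_*$ from $\cQ$ and redefine $\cE$ accordingly. This changes $\Sigma$ by $O(|\cP|X/(PL))$. Put $Q=\prod_{q\in\cQ}q$.

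Let $\sigma$ be the sum of $1/d$ over all products $d$ of $R$ distinct primes from $\cQ$. These products are at most $L^{CR}$. By the pigeonhole principle there is a power of two $H\le2L^{CR}$ such that the set $\cD$ of those products which lie in $(H/2,H]$ satisfies
\begin{equation}\label{sizeD}
H\sigma\ll|\cD|R\log L .
\end{equation}
For $d\in\cD$ we shall replace $n=pu$ by $m=du$.

\begin{definition}
Given $p\in\cP$, $d\in\cD$ and a positive multiple $m$ of $d$, put
\[
m_i=d\,\ell_i(pm/d)=a_ipm+b_id .
\]
We call $(p,m,d)$ an \emph{edge} if $\omega_\cQ(m)=R+3$ and $\omega_\cQ(m_i)=R+J$ for all $i$. Its \emph{tail} is $m$, and its \emph{heads} are the triples $(p,i,m_i)$. The \emph{block} at $t$ is the set of edges with $t<m\le t+H$.
\end{definition}

In the block at $t$ we index edges by $(p,m-t,d)$, tails by $m-t$, and heads by $(p,i,m_i-a_ipt)$. With this indexing the block depends only on $t\bmod Q$. Let $E$, $N_1$ and $N_2$ be its numbers of edges, distinct tails and distinct heads.

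\begin{lemma}\label{blocks}
On average over $t\bmod Q$,
\[
\EE E\le2|\cP||\cD|,\qquad \EE N_1\ll|\cD|R^{-2}\log L,\qquad \EE N_2\ll|\cP||\cD|L^{-4}.
\]
\end{lemma}

\begin{proof}
The first bound holds because $H/d\le2$ for $d\in\cD$. An integer with $\omega_\cQ=R+j$ is divisible by $\binom{R+j}{j}$ products of $R$ distinct primes from $\cQ$, and the mean number of such divisors is $\sigma$. So these integers have density $O_j(\sigma R^{-j})$. This gives $\EE N_1\ll H\sigma R^{-3}$.

For each head we have $m_i-a_ipt\ll PH$, and $a_ipt$ is uniformly distributed modulo $Q$. Hence $\EE N_2\ll|\cP|PH\sigma R^{-J}$. We conclude by \eqref{sizeD}, since $P\le L^A$ and $R^J\asymp L^{A+5}$.
\end{proof}

\section{Counting kernel vectors}\label{sec:ranks}

Let $U$ be a set of $h$ odd primes, with $h$ large. For an integer $g$ prime to these, define $\chi_g\in\FF_2^U$ by $(-1)^{\chi_g(q)}=(g/q)$. Let
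\[
D_\nu=g_\nu\prod_{q\in U}q^*\qquad(1\le\nu\le K)
\]
be distinct fundamental discriminants of sign $\epsilon$, with R\'edei matrices $M_\nu$. Let $\Omega$ be the set of primes dividing $2g_1\cdots g_K$. In this section we assume that $|\Omega|\le h^{1/3}$, and that the following holds.
\begin{itemize}
\item[(B)] For every non-square product $g$ of elements of $\{-1\}\cup\Omega$, the vector $\chi_g$ takes each of the values $0$ and $1$ at least $h/3$ times.
\end{itemize}
Let $\Lambda$ be the random matrix
\[
\Lambda=\sum_{q<q'\text{ in }U}\beta_{qq'}(e_q+e_{q'})(e_q+e_{q'})^{\mathsf T},
\]
where the $e_q$ are the standard basis vectors and the $\beta_{qq'}\in\FF_2$ are independent and uniform. Adding $\Lambda$ to $M_\nu$ replaces the Legendre symbols between the primes of $U$ by random signs, subject to quadratic reciprocity. Put
\[
\rho_\nu=\dim\ker(M_\nu+\Lambda)-1,\qquad\Phi_v(\rho)=\prod_{j=0}^{v-1}(2^\rho-2^j).
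\]
Thus $\Phi_v(\rho)$ counts linearly independent $v$-tuples in $\FF_2^\rho$. Let $\kappa=0$ if $\epsilon=-$, and $\kappa=1$ if $\epsilon=+$.

\begin{lemma}\label{moments}
If $v_1,\dots,v_K\ge0$ and $v=\sum v_\nu\le h^{1/3}$, then
\[
\EE\prod_{\nu}\Phi_{v_\nu}(\rho_\nu)=2^{-\kappa v}+O(2^{-h/4}).
\]
\end{lemma}

\begin{proof}
Let $B$ be the R\'edei matrix of $\prod_{q\in U}q^*$. Quadratic reciprocity gives
\begin{equation}\label{recip}
B+B^{\mathsf T}=\chi_{-1}\chi_{-1}^{\mathsf T}+\diag(\chi_{-1}).
\end{equation}
The $U\times U$ block of $M_\nu$ is $B+\diag(\chi_{g_\nu})$. For $q\mid g_\nu$, row $q$ of $M_\nu$ restricts to $\chi_q$ on $U$, and column $q$ restricts to $\chi_{q^*}$.

Suppose that $h'$ primes of $U$ are $3\bmod4$. By \eqref{recip}, the sum of the rows of $M_\nu$ indexed by $U$ restricts on $U$ to $\chi_g$, where $g=(-1)^{h'+1}g_\nu=-\epsilon|g_\nu|$. Consider this sum together with the rows outside $U$. By (B), these vectors span a space of dimension at least $\omega(g_\nu)+\kappa$. Equality holds trivially if $\kappa=1$, and by Lemma \ref{redei} if $\kappa=0$.

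Fix $q_0\in U$ and put $n=h-1$. Let $\Gamma_\nu$ be the space of vectors $\xi$ such that $\xi(q_0)=0$ and $M_\nu\xi$ is a vector of even weight supported on $U$. We have just shown that $\dim\Gamma_\nu=n-\kappa$. Write $\bar\xi$ for the restriction of $\xi$ to $U$. It lies in the $n$-dimensional space $W$ of vectors vanishing at $q_0$. Since $M_\nu+\Lambda$ kills the all-ones vector,
\[
\rho_\nu=\dim\{\xi\in\Gamma_\nu:\Lambda\bar\xi=M_\nu\xi\}.
\]
The vectors of even weight form the dual of $W$, and $\Lambda$ induces a uniformly random symmetric bilinear form on $W$.

Let $\nu_1,\dots,\nu_v$ list each $\nu$ exactly $v_\nu$ times. Call a tuple $(\xi_i)\in\prod_i\Gamma_{\nu_i}$ \emph{admissible} if, for each $\nu$, the $\xi_i$ with $\nu_i=\nu$ are linearly independent. The required expectation is the sum over admissible tuples of the probability that
\begin{equation}\label{system}
\Lambda\bar\xi_i=M_{\nu_i}\xi_i\qquad(1\le i\le v).
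\end{equation}

\emph{Tuples with independent $\bar\xi_i$.} These are all admissible. They make up all but a proportion $O(2^{v+|\Omega|-n})$ of the $2^{(n-\kappa)v}$ tuples. Put
\[
\Psi_{ij}=\langle M_{\nu_i}\xi_i,\bar\xi_j\rangle+\langle M_{\nu_j}\xi_j,\bar\xi_i\rangle .
\]
The probability of \eqref{system} is $2^{-vn+\binom v2}$ if $\Psi_{ij}=0$ for all $i<j$, and it is zero otherwise.

On vectors supported on $U$, the bilinear form $\Psi_{ij}$ has matrix
\[
\chi_{-1}\chi_{-1}^{\mathsf T}+\diag(\chi_{-g_{\nu_i}g_{\nu_j}}).
\]
The integer $-g_{\nu_i}g_{\nu_j}$ is negative, so this matrix has rank at least $h/3-1$ by (B). Hence $\Psi_{ij}$ has rank at least $h/3-O(|\Omega|)$ on $\Gamma_{\nu_i}\times\Gamma_{\nu_j}$.

Let $\Psi$ be a sum of distinct forms $\Psi_{i'j'}$ that includes $\Psi_{ij}$. Fixing all variables other than $\xi_i$ and $\xi_j$ shows that the mean of $(-1)^\Psi$ is at most $2^{-h/3+O(|\Omega|)}$ in absolute value. By orthogonality, all the $\Psi_{ij}$ vanish on a proportion $2^{-\binom v2}+O(2^{-h/3+O(|\Omega|)})$ of tuples. The tuples with independent $\bar\xi_i$ therefore contribute
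\[
2^{-\kappa v}+O\big(2^{-h/3+O(h^{2/3})}\big).
\]

\emph{Tuples with dependent $\bar\xi_i$.} Fix the space $\mathcal R\subseteq\FF_2^v$ of linear relations among the $\bar\xi_i$, and the coordinates of the $\xi_i$ outside $U$. There are $2^{O(h^{2/3})}$ choices. Put $b=\dim\mathcal R^\perp$. For every $q\in U$ the vector $(\xi_i(q))_i$ lies in $\mathcal R^\perp$, and \eqref{system} has probability at most $2^{-bn+\binom b2}$.

Let $I$ be a minimal non-empty set whose indicator lies in $\mathcal R$. Adding the equations \eqref{system} over $i\in I$ gives the necessary condition
\begin{equation}\label{circuit}
\sum_{i\in I}\chi_{g_{\nu_i}}(q)\,\xi_i(q)=\sum_{i\in I}\sum_{q'\mid g_{\nu_i}}\xi_i(q')\chi_{q'^*}(q)\qquad(q\in U),
\end{equation}
whose right-hand side has been fixed.

Suppose first that the $\nu_i$ with $i\in I$ all coincide. Then the left-hand side vanishes. For an admissible tuple, $\sum_{i\in I}\xi_i$ is a non-zero vector supported outside $U$. By (B) the right-hand side is then non-zero for some $q$, so there is no contribution.

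Otherwise (B) provides at least $h/3$ primes $q$ for which $\{i\in I:\chi_{g_{\nu_i}}(q)=1\}$ is a non-empty proper subset of $I$. Its indicator is not in $\mathcal R$, by minimality. For each such $q$, condition \eqref{circuit} confines $(\xi_i(q))_i$ to half of $\mathcal R^\perp$. This leaves at most $2^{bn-h/3+1}$ tuples. In total, the tuples with dependent $\bar\xi_i$ contribute $O(2^{-h/3+O(h^{2/3})})$.
\end{proof}

\begin{lemma}\label{mixing}
Let $V>r$ be an integer with $1\le K\le2V$ and $KV\le h^{1/3}$. Then
\[
\EE\prod_{\nu=1}^K\big(\one_{\rho_\nu=r}-\pi_\epsilon(r)\big)\ll2^{-V^2/3}.
\]
\end{lemma}

\begin{proof}
For $j\ge0$ put
\[
c_{r+j}=\frac{(-1)^j\,2^{\binom j2+rj-(r+j)^2}}{\eta_r\eta_j},
\]
so that $c_v\ll2^{-v^2/2}$. Euler's identity $\sum_j(-x)^j2^{-\binom j2}/\eta_j=\prod_{i\ge0}(1-2^{-i}x)$, taken at $x=2^{-r-\kappa-1}$, gives
\[
\sum_{v\ge r}c_v2^{-\kappa v}=\pi_\epsilon(r).
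\]
In terms of Gaussian binomial coefficients with base $2$ we have
\[
c_{r+j}\Phi_{r+j}(\rho)=(-1)^j2^{\binom j2}\gauss{\rho}{r}\gauss{\rho-r}{j},
\]
where both sides are zero for $\rho<r$. For $N\ge1$, induction on $i$ gives
\[
\sum_{j=0}^i(-1)^j2^{\binom j2}\gauss Nj=(-1)^i2^{\binom{i+1}2}\gauss{N-1}i .
\]
Moreover $\gauss{N-1}i\le\gauss N{i+1}$. It follows that the series $\sum_{v\ge r}c_v\Phi_v(\rho)$ equals $\one_{\rho=r}$, and that each truncation error is at most the first omitted term in absolute value.

Put $f_\nu=\one_{\rho_\nu=r}-\pi_\epsilon(r)$ and
\[
\tilde f_\nu=\sum_{r\le v<V}c_v\big(\Phi_v(\rho_\nu)-2^{-\kappa v}\big),\qquad
\Delta_\nu=|c_V|\Phi_V(\rho_\nu)+\sum_{v\ge V}|c_v| .
\]
Then $|f_\nu-\tilde f_\nu|\le\Delta_\nu$. Since $|f_\nu|\le1$, we get $|\prod f_\nu-\prod\tilde f_\nu|\le\prod(1+\Delta_\nu)-1$. Expanding the products and applying Lemma \ref{moments} gives
\[
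\EE\prod\tilde f_\nu\ll e^{O(K)}2^{-h/4},\qquad
\EE\prod(1+\Delta_\nu)=\big(1+O(2^{-V^2/2})\big)^K+O(e^{O(K)}2^{-h/4}).
\]
The lemma follows, because $K\le2V$ and $V^2\le h^{2/3}$.
\end{proof}

\section{Analytic lemmas}\label{sec:analytic}

We return to the notation of Section \ref{sec:param} and put
\[
k=R(\log L)^2,\qquad z=\exp(L^{C+1}),\qquad z_j=z(1+L^{-2})^j\quad(j\ge0).
\]
Let $y$ be the largest $z_j$ not exceeding $X^{1/(4LH)}$. Since $H=(\log X)^{o(1)}$, we have $H<z<y$. We call a prime \emph{medium} if it lies in $(z,y]$.

\begin{lemma}\label{brun}
Prescribe a sign for each $p\in\cP$. The sum of $1/q$ over the medium primes $q$ for which every $(p/q)$ has the prescribed sign is $O(2^{-|\cP|}L)$.
\end{lemma}

\begin{proof}
The conditions select a proportion $2^{-|\cP|}$ of the reduced classes modulo $4\prod_{p\in\cP}p$, and this modulus is at most $\sqrt z$. Apply the Brun--Titchmarsh inequality on dyadic intervals.
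\end{proof}

We shall also use the following bilinear estimate.

\begin{lemma}[{\cite[Lemma 2]{FI}}]\label{bilinear}
If $\alpha_m$ and $\beta_n$ are supported on odd integers and bounded by $1$ in absolute value, then
\[
\sum_{m\le M}\sum_{n\le N}\alpha_m\beta_n\leg mn\ll(MN^{5/6}+M^{5/6}N)(\log3MN)^{7/6}.
\]
\end{lemma}

Let $m\ge1$ satisfy $\omega_\cQ(m)=R+3$. The set $\cD(m)$ of its divisors in $\cD$ has at most $\binom{R+3}3\le R^3$ elements. For a prime $p\nmid2m$, let $x$ be the vector of symbols $(p/q)$ at the medium primes $q\mid m$. Let $c$ consist of $p\bmod8$ and the symbols $(p/q)$ at the other odd primes $q\mid m$. By Lemma \ref{redei} we can write
\[
f(pm/d)=f_{m,d}(c,x)\qquad(d\in\cD(m)).
\]
By Dirichlet's theorem every pair $(c,x)$ arises from infinitely many primes $p$, so $f_{m,d}$ is defined everywhere. We write $\EE_x$ for the mean over all sign vectors $x$.

\begin{definition}
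Such an integer $m$ is \emph{good} if the following hold.
\begin{itemize}
\item[(G1)] We have $\omega(m)\le2L$, and at most $k$ of the primes dividing $m$ are not medium.
\item[(G2)] For every $c$ and every non-empty $I\subseteq\cD(m)$,
\[
\Big|\EE_x\prod_{d\in I}f_{m,d}(c,x)\Big|\le2^{-R^3}.
\]
\end{itemize}
\end{definition}

\begin{lemma}\label{good}
Uniformly for $d_0\in\cD$ and $X/L^C\le Z\le X$, there are only $o(Z)$ integers $u\le Z$ such that $\omega_\cQ(d_0u)=R+3$ and $d_0u$ is not good.
\end{lemma}

\begin{proof}
Write $u=u_0q_1\cdots q_h$, where $u_0$ is $z$-smooth and $z<q_1\le\dots\le q_h$. All but $o(Z)$ of the integers $u\le Z$ have the following properties:
\begin{itemize}
\item[(i)] $L/2\le h\le3L/2$;
\item[(ii)] at most $R$ prime factors of $u$ are below $2\exp(L^{2C+6})$, and at most $k-2R$ exceed $y$;
\item[(iii)] the $q_i$ lie in distinct intervals $(z_j,z_{j+1}]$;
\item[(iv)] $q_*\nmid u$ and $u\le Z(1+L^{-2})^{-2L}$.
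\end{itemize}
Indeed, the two counts in (ii) have means $O(\log L)$ and $O(R\log L)$, so (ii) follows from Markov's inequality. The exceptions to (iii) have density at most $\sum_{q>z}\sum_{q\le q'\le2q}1/(qq')=o(1)$. The Hardy--Ramanujan theorem then gives (i), and (iv) is clear.

A \emph{box} is obtained from such a $u$ by fixing $u_0$ and letting each $q_i$ range over the primes of its interval. Distinct boxes are disjoint subsets of $[1,Z]$. Fix a box for which $m_0=d_0u_0$ has $\omega_\cQ(m_0)=R+3$. We have $\omega(m_0)\le2R$, and $m=d_0u$ satisfies (G1) throughout the box. It suffices to show that (G2) holds with probability $1-o(1)$, uniformly in the box. Note that the $q_i$ are now independent, and that the set $\cD(m)$ and the set of $i$ with $q_i$ medium are constant.

Let $\alpha$ be the list of all residues $q_i\bmod8$ and all symbols $(q/q_i)$ with $q\mid m_0$. Let $\beta$ be the list of symbols $(q_i/q_j)$ with $i<j$. Together they determine the functions $f_{m,d}$.

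Let $g$ be a non-square product of distinct factors taken from $-1$ and the primes dividing $2m_0$. The character $(g/\cdot)$ has conductor at most $8z^{2R}\le\exp(L^{C+2})$, and this conductor is prime to $q_*$. By \eqref{page} and (ii), the symbol $(g/q_i)$ has mean $o(1)$ for all but $R$ values of $i$. There are $2^{O(R)}$ choices of $g$. By Hoeffding's inequality, with probability $1-o(1)$ each of these characters takes each sign on at least $h/3$ of the $q_i$. In this case we call $\alpha$ \emph{balanced}.

Next consider the indicator of a given value of $\alpha$, multiplied by a non-empty product of entries of $\beta$. Choose a factor $(q_i/q_j)$ of this product and fix the other primes. The interval $(z_l,z_{l+1}]$ contains $\gg z_l/(L^2\log X)$ primes, so Lemma \ref{bilinear} bounds the mean by $O(z^{-1/6}(\log X)^4)$. The pair $(\alpha,\beta)$ takes $e^{O(L^2)}$ values. By Fourier inversion, its law is within $o(1)$ in total variation of the law in which $\alpha$ is unchanged and $\beta$ is uniform and independent of $\alpha$. We may therefore fix a balanced $\alpha$ and take $\beta$ to be uniform.

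Fix $c$ and $I$. Then
\begin{equation}\label{second}
\EE_\beta\Big(\EE_x\prod_{d\in I}f_{m,d}(c,x)\Big)^2=\EE_{x,x'}\,\EE_\beta\prod_{d\in I}f_{m,d}(c,x)f_{m,d}(c,x').
\end{equation}
Choose a point of the box with the given $\alpha$, and put $U=\{q_1,\dots,q_h\}$. Choose distinct primes $p,p'$ realizing $(c,x)$ and $(c,x')$. The fields $\QQ(\sqrt{\epsilon pm/d})$ and $\QQ(\sqrt{\epsilon p'm/d})$, with $d\in I$, have $K=2|I|\le2R^3$ distinct discriminants. All of them are divisible by every prime in $U$, and $|\Omega|\le2R+3$. The inner mean on the right of \eqref{second} is exactly the mean in Lemma \ref{mixing}.

For products $g$ in which $p$ and $p'$ occur to even powers, condition (B) holds because $\alpha$ is balanced. For the other $g$, the restriction of $\chi_g$ to the medium primes is uniformly distributed as $x$ and $x'$ vary. All but $k$ primes of $U$ are medium. Hence (B) fails for a proportion at most $e^{-c'L}$ of the pairs $(x,x')$, for some $c'>0$.

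For the remaining pairs we apply Lemma \ref{mixing} with $V=R^3$, which is allowed since $2R^6\le(L/2)^{1/3}$. Thus \eqref{second} is $O(2^{-R^5})$. There are at most $2^{k+2+R^3}$ pairs $(c,I)$. By Markov's inequality, (G2) fails with probability $O(2^{k+3R^3-R^5})=o(1)$.
\end{proof}

\begin{lemma}\label{mgf}
Let $m$ be good, and let $\delta$ and $\gamma_d$, for $d\in I\subseteq\cD(m)$, be real numbers in $[-1,1]$. Then for every $c$,
\[
\EE_x\exp\Big(\delta\sum_{d\in I}\gamma_df_{m,d}(c,x)\Big)\le2\exp(\delta^2|I|).
\]
\end{lemma}

\begin{proof}
Bound each factor $\exp(\delta\gamma_df_{m,d})$ by $(1+\delta^2)+\delta\gamma_df_{m,d}$ and expand the product. By (G2) the mean is at most $(1+\delta^2)^{|I|}(1+2^{|I|}2^{-R^3})$, and $|I|\le R^3$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

\subsection{Passing to blocks}
Call a head $(p,i,m_i)$ \emph{regular} if $m_i>0$ and $\omega(m_i)\le L^{3/2}$. We give the edge $(p,m,d)$ the weight
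\[
\gamma(p,m,d)=w(pm/d)\prod_{i=1}^sG_i(m_i/d)
\]
if $pm\le dX$, $p\nmid m$, its tail is good and all its heads are regular. Otherwise we give it weight zero. Put
\[
S(t)=\sum_{(p,m,d)\text{ in the block at }t}\gamma(p,m,d)f(pm/d),\qquad Y=HX/P.
\]

Fix $p\in\cP$ and $d\in\cD$. We claim that for all but $o(X/p)$ of the integers $u\le X/p$, the triple $(p,du,d)$ is an edge exactly when $pu\in\cE$, and that in this case $\gamma(p,du,d)f(pu)=F(pu)$. An exception must be of one of the following kinds:
\begin{itemize}
\item $d$ has a common factor with $u\prod_i\ell_i(pu)$, or $p\mid u$;
\item some $\ell_i(pu)$ is non-positive or has more than $L^{3/2}-R$ prime factors;
\item $\omega_\cQ(du)=R+3$ and $du$ is not good.
\end{itemize}
The first kind has proportion $O(R/L^3)$. The second is rare because $\omega(\ell_i(pu))$ has mean $O(L)$, and the third is rare by Lemma \ref{good}. This proves the claim.

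An edge with $m>Y$ has weight zero, and an edge with $H<m\le Y$ lies in exactly $H$ of the blocks at $1\le t\le Y$. The edges with $m\le H$ are negligible. Summing over $p$ and $d$, we obtain
\[
|\cD|\,\Sigma=\frac1H\sum_{t\le Y}S(t)+o\Big(\frac{|\cP||\cD|X}P\Big).
\]
So \eqref{goal} will follow once we prove that
\begin{equation}\label{goal2}
\EE_{t\le Y}S(t)=o(|\cP||\cD|).
\end{equation}

\subsection{The exponential moment of a block}
Let $Q'$ be the product of $Q$ and the period of $w$. Then $Q'=X^{o(1)}$.

\begin{lemma}\label{key}
Let $t$ be uniformly distributed over the integers in $[1,Y]$ that lie in a given class modulo $Q'$. For $|\delta|\le1$,
\[
\log\EE\,e^{\delta S(t)}\le\delta^2E+O\big(\log(E+2)+N_1|\cP|k+N_2L^3\big).
\]
\end{lemma}

\begin{proof}
The class of $t$ determines the indexed block. It also determines the values $w(pm/d)$, and the primes of $\cQ$ that divide each tail and each head.

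The \emph{label} of a positive integer consists of the profile of its radical and, for each prime factor in increasing order, the parity of its exponent and whether it is medium, in $\cQ$, or neither. Integers with at most $N$ prime factors have $e^{O(N^2)}$ possible labels. We define the \emph{record} of $t$ to consist of:
\begin{itemize}
\item[(a)] the set of good tails and their labels;
\item[(b)] for each good tail $m$ and each $p\in\cP$, the list of symbols $(p/q)\in\{0,\pm1\}$ at the odd primes $q\mid m$ that are not medium;
\item[(c)] the set of regular heads and the labels of their entries $m_i$;
\item[(d)] the set of edges with $pm\le dX$.
\end{itemize}
The set in (d) decreases as $t$ increases, so it takes at most $E+1$ values. By (G1) and $|\cP|\ge L^2$, the number of records is at most
\begin{equation}\label{records}
(E+1)\exp\big(O(N_1|\cP|k+N_2L^3)\big).
\end{equation}

Fix a record that occurs. We know which primes of $\cQ$ divide a given head, and its label gives their positions. So the label determines the profile of the square-free part of $m_i/d$. It follows that the record determines every weight $\gamma(p,m,d)$. In the same way it determines, for each good tail $m$, the functions $f_{m,d}$ and the value of $c$ attached to each $p\in\cP$ not dividing $m$.

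For a good tail $m$ and $p\in\cP$, let $x_{m,p}$ be the vector of symbols $(p/q)$ at the medium primes $q\mid m$, taken in increasing order. Let $\mathbf x(t)$ be the collection of all these vectors. For the $t$ with our record we then have $S(t)=S^*(\mathbf x(t))$, where $S^*$ depends only on the record.

Let $\nu\le2LN_1$ be the total number of medium prime factors of the good tails. It is determined by the record, and $\mathbf x$ consists of $\nu|\cP|$ signs. If these signs are independent and uniform, then Lemma \ref{mgf} applies separately to each pair $(m,p)$. Hence
\begin{equation}\label{uniform}
2^{-\nu|\cP|}\sum_{\mathbf x}e^{\delta S^*(\mathbf x)}\le2^{N_1|\cP|}e^{\delta^2E}.
\end{equation}

It remains to bound the probability that $t$ has our record and a given value of $\mathbf x(t)$. List the medium prime factors of the good tails, tail by tail, as $q_1,\dots,q_\nu$. They are distinct because $z>H$, they are prime to $Q'$, and their product is at most $y^{2LH}\le\sqrt X$. A given list confines $t$ to one class modulo $q_1\cdots q_\nu$, so it has probability $O(1/(q_1\cdots q_\nu))$. The value of $\mathbf x$ prescribes $(p/q_j)$ for every $p\in\cP$ and every $j$. Summing over lists with Lemma \ref{brun}, we find that the probability is
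\[
\ll\big(O(L)\big)^\nu\,2^{-\nu|\cP|}\le e^{O(N_1L^2)}\,2^{-\nu|\cP|}.
\]
We combine this with \eqref{uniform} and sum over records using \eqref{records}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
Fix $0<\delta\le1$. Apply Lemma \ref{key} with $\delta$ and with $-\delta$. By Jensen's inequality, in each class modulo $Q'$ we have
\[
|\EE S(t)|\le\delta E+\delta^{-1}O\big(\log(E+2)+N_1|\cP|k+N_2L^3\big).
\]
Each class contains $(1+o(1))Y/Q'$ values of $t$. Averaging over the classes, with Lemma \ref{blocks} and the concavity of the logarithm, gives
\[
\frac{|\EE_{t\le Y}S(t)|}{|\cP||\cD|}\ll\delta+\frac1\delta\left(\frac{\log(|\cP||\cD|)}{|\cP||\cD|}+\frac{(\log L)^3}{R}+\frac1L\right).
\]
The bracket tends to zero and $\delta$ is arbitrary. This proves \eqref{goal2}, and hence \eqref{goal}. The proposition follows by Lemma \ref{reduction}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
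We use induction on $s$, the case $s=0$ being trivial. Write $\ell_1(n)=an+b$ and put $N=\epsilon_1\ell_1(n)$. Apart from $O(1)$ values, $N$ runs over the integers in $[1,|a|X]$ in one class modulo $|a|$. Let $w$ be the indicator of this class.

For $i\ge2$ we have $a^2\ell_i(n)=\epsilon_i\ell_i'(N)$, where $\ell_i'\in\ZZ[N]$ is linear with positive leading coefficient. The polynomials $N,\ell_2',\dots,\ell_s'$ are pairwise non-proportional. Let $G_i$ be the indicator of the positive integers $m$ with $r_4(\epsilon_im)=r_i$. Proposition \ref{prop}, with $\epsilon=\epsilon_1$ and $r=r_1$, gives
\[
\sum_{n\le X}\big(\one_{r_4(\ell_1(n))=r_1}-\pi_{\epsilon_1}(r_1)\big)\prod_{i=2}^s\one_{r_4(\ell_i(n))=r_i}=o(X).
\]
The induction hypothesis for $\ell_2,\dots,\ell_s$ completes the proof.
\end{proof}

\end{document}
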